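# MODULAR CURVES OF GENUS AT LEAST 2: CLASSIFICATION AND LEVELS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every new modular curve over $\mathbb Q$ of genus greater than 516 is $X_0^+(p)$ or a quotient of $X_1(p)$ by diamond operators, with $p$ prime. The number 516 cannot be lowered. We also show that a parametrization of a curve of genus $g\ge2$ by some $X_1(N)$ over a fixed number field, new or not, has level $O(g^{1+\epsilon})$ once substitutions $z\mapsto mz$ are removed. The precise form of this bound is optimal up to a constant.

## 1. Introduction

A curve $C/\mathbb Q$ is modular if some $X_1(N)$ dominates it over $\mathbb Q$. It is *new of level $N$* if, moreover, its regular differentials pull back to the new subspace of $S_2(\Gamma_1(N))$. Since there are no oldforms of prime level $p$, two families of new curves are evident: the quotients $X_H(p)$ of $X_1(p)$ by groups $H$ of diamond operators, and the curves $X_0^+(p)$. Our first aim is to show that in large genus there is nothing else. Our second aim is to bound the level of an arbitrary parametrization in terms of the genus.

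In [GG03] it is proved that there are exactly 149 new curves of genus 2 with $\mathbb Q$-simple jacobian. In [BGGP05] all new curves of genus 2 are found, and those of each genus $g\ge2$ are shown to be finite in number, with the estimate $\exp((6+o(1))g^2)$. For curves that need not be new, finiteness is conjectured there and proved under restrictions on the level. Computations in genus 3 appear in [GO10]. In [DO25] it is conjectured, and checked for $p<3000$, that $X_0(p)\to X_0^+(p)$ is the only $\mathbb Q$-morphism of degree $>1$ from $X_0(p)$ to a curve of genus $\ge2$.

In section 2 we introduce standard and exceptional parametrizations and state our two theorems. Sections 3 and 4 study the group of symmetries of a parametrization. In section 5 we classify the new curves of genus $>516$, and count new curves asymptotically. Sections 6 and 7 contain the bound for the level, which gives the finiteness of the morphisms themselves and not only of their targets. Section 8 gives two examples.

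## 2. Modular parametrizations

Let $k\subset\mathbb C$ be a number field. Unless indicated, constants implied by $\ll$ and $O(\cdot)$ depend only on $k$. We use the $\mathbb Q$-model of $X_1(N)$ whose functions have rational $q$-expansions. Let $\mathfrak H$ be the upper half-plane, $G=\mathrm{PGL}_2^+(\mathbb Q)$, and
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \bar u(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.$$
For a discrete group $\Gamma\subset G$ containing some $\Gamma_1(N)$, let $X_\Gamma$ be the compactified quotient and put $\mu(\Gamma)=\frac3\pi\operatorname{area}(\Gamma\backslash\mathfrak H)$. The genus of $X_\Gamma$ is at most $1+\mu(\Gamma)/12$. The group $\Gamma_0^*(N)$ is generated by $\Gamma_0(N)$ and the Atkin–Lehner elements $w_Q$, and we put
$$\mu^*(N)=\mu(\Gamma_0^*(N))=N\prod_{p\mid N}\frac{1+1/p}{2}.$$

**Definition 2.1.** A *parametrization* over $k$ is a nonconstant $k$-morphism $\pi:X_1(N)\to C$, where $C$ is a nonsingular projective curve of genus $g\ge2$. Two parametrizations are identified if the maps they induce on $\mathfrak H$ agree up to a $k$-isomorphism of the targets. The *level* is the least possible $N$.

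Put $V_\pi=\pi^*H^0(C_{\mathbb C},\Omega^1)\subset S_2(\Gamma_1(N))$ and $\Gamma_\pi=\{\gamma\in G:\pi\circ\gamma=\pi\}$. The orbits of $\Gamma_\pi$ lie in fibres of $\pi$, so $\Gamma_1(N)$ has finite index in $\Gamma_\pi$.

**Definition 2.2.** We call $\pi$ *standard* if $X_{\Gamma_\pi}\to C_{\mathbb C}$ is an isomorphism, and *exceptional* otherwise. We call $\pi$ *reduced* if $u(x)\in\Gamma_\pi$ only for $x\in\mathbb Z$.

**Theorem 2.1.** *Let $C/\mathbb Q$ be a new modular curve of level $N$ and genus $g>516$. Then $N$ is a prime $p$, and $C$ is $\mathbb Q$-isomorphic to $X_0^+(p)$ or to some $X_H(p)$. If $J(C)$ is $\mathbb Q$-simple, then $C\simeq X_0^+(p)$. There is a new curve of genus 516 and level 169.*

**Theorem 2.2.** *Let $k$ be a number field.*

1. *Every reduced parametrization over $k$, of level $N$ and genus $g$, satisfies $\mu^*(N)\ll g$. In particular $N\ll_\epsilon g^{1+\epsilon}$.*
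2. *There are only finitely many exceptional reduced parametrizations over $k$, all levels and genera taken together.*

**Remark 2.1.** The bound (1) is optimal up to the constant. For large squarefree $N$, the map $X_1(N)\to X_0^*(N)$ is reduced of level $N$, and its target has genus at most $1+\mu^*(N)/12$.

By the de Franchis–Severi theorem, (1) leaves finitely many reduced parametrizations of each genus. In view of the next lemma, this contains Conjecture 1.1 of [BGGP05].

**Lemma 2.3.** *If $\pi$ has level $N$, then $\bar u(x)\in\Gamma_\pi$ if and only if $x\in N\mathbb Z$. Every parametrization has the form $\pi_0(mz)$, with $\pi_0$ reduced and $m\ge1$ an integer.*

*Proof.* By row operations, $u(\mathbb Z_p)$ and $\bar u(M\mathbb Z_p)$ generate the closure of $\Gamma_1(M)$ in $\mathrm{SL}_2(\mathbb Z_p)$. Hence a congruence subgroup containing $u(1)$ and $\bar u(M)$ contains $\Gamma_1(M)$. If $\bar u(x)\in\Gamma_\pi$, a power of $u(1)\bar u(x)$ lies in $\Gamma_1(N)$, so its trace $2+x$ is an integer. This proves the first assertion.

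The translations in $\Gamma_\pi$ form a group $u(m^{-1}\mathbb Z)$. The map $\pi_0(z)=\pi(z/m)$ has $q$-expansions over $k$, and is invariant under $u(1)$ and a congruence subgroup. So it is a reduced parametrization. □

**Lemma 2.4.** *We have $\operatorname{gon}(X_\Gamma)>\mu(\Gamma)/120$. The target of a parametrization satisfies $\operatorname{gon}(C)>(g-1)/10$.*

*Proof.* By [Abr96], a nonconstant function on $X_1(N)_{\mathbb C}$ has degree at least $\frac7{800}\mu(\Gamma_1(N))$. Pull back a function from $X_\Gamma$ or from $C$. In the second case use the Hurwitz inequality $12(g-1)\deg\pi\le\mu(\Gamma_1(N))$, as in [BGGP05]. □

The proofs of the theorems have five stages.

1. **Descending.** If a Hecke operator of small degree preserves $V_\pi$, then $\pi$ is standard.
2. **Normalizing.** Up to bounded index, $\Gamma_\pi$ lies in $\Gamma_0^*(N)$.
3. **Classifying.** The absence of oldforms then gives Theorem 2.1.
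4. **Estimating.** The expansion of $\pi$ at $\infty$ bounds the conductor of $J(C)$.
5. **Bounding.** The conductor bounds the level, and Theorem 2.2 follows.

The level, and the properties of being reduced or standard, do not change when $k$ is enlarged. From now on we assume that $k/\mathbb Q$ is Galois.

## 3. Descending

**Lemma 3.1.** *If $\pi$ has level $N$ and the prime $\ell\nmid N$ splits completely in $k$, then $T_\ell V_\pi\subset V_\pi$.*

*Proof.* Take a prime $\lambda\ne\ell$. Over $\overline{\mathbb Q}_\lambda$, the Tate module of $J_1(N)$ is a sum of irreducible two-dimensional representations attached to newforms. On each of them $T_\ell$ is a scalar, determined by the characteristic polynomial of $\mathrm{Frob}_\ell$.

By Clifford's theorem, their restrictions to $\operatorname{Gal}(\overline{\mathbb Q}/k)$ are semisimple, and two restrictions with a common constituent are isomorphic. This group contains $\mathrm{Frob}_\ell$, so $T_\ell$ is a scalar on each of its isotypic components. Therefore $T_\ell$ preserves every abelian subvariety defined over $k$. Finally, $V_\pi$ consists of the differentials that vanish on $(\ker\pi_*)^0$. □

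By multiplicity one, the space $V_\pi$ of a new curve of level $N$ is therefore spanned by newforms. Such a $\pi$ is reduced of level $N$, and $V_\pi$ is also stable under $T_\ell=U_\ell$ for $\ell\mid N$.

The first part of the next proof adapts an argument used for automorphisms in [KM88].

**Proposition 3.2.** *Let $\ell$ be a prime, possibly dividing $N$. If $T_\ell V_\pi\subset V_\pi$ and $\operatorname{gon}(C)>2\ell+2$, then $\pi$ is standard.*

*Proof.* Put $\Gamma=\Gamma_1(N)$ and $\alpha=\operatorname{diag}(1,\ell)$. Write $\Gamma\alpha\Gamma=\bigsqcup_i\Gamma\gamma_i$ and $D(z)=\sum_i\pi(\gamma_iz)$. This divisor has degree at most $\ell+1$. Call a holomorphic map $\theta$ from a disc in $\mathfrak H$ to $\mathfrak H$ a *symmetry* if $\pi\circ\theta=\pi$.

For every regular differential $\omega$ on $C$, the form $\sum_i\gamma_i^*\pi^*\omega$ lies in $V_\pi$, so it is fixed by $\theta$. By Abel's theorem, the class of $D(\theta z)-D(z)$ is constant. Hence
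$$D(\theta z)+D(w)\sim D(z)+D(\theta w).$$
The gonality hypothesis makes this an equality of divisors. Taking $w$ general gives $D(\theta z)=D(z)$. So for each $i$ there is a $j$ such that $\gamma_j\theta\gamma_i^{-1}$ is again a symmetry.

Remove from $C$ the branch values and the images of the cusps, and let $\mathfrak H'\subset\mathfrak H$ be the preimage of the rest. Let $e(z)$ be the norm of $d\pi$ at $z$ for the hyperbolic metrics. The function
$$r(z)=\max\{e(z)/e(z'):\pi(z')=\pi(z)\}$$
is continuous and $\Gamma$-invariant on $\mathfrak H'$, and its minimum on each fibre is 1. It is the largest hyperbolic dilation at $z$ of a symmetry. Consequently $r(\gamma_iz)\ge r(z)$ whenever both sides are defined.

For all but countably many $z$ we have $Gz\subset\mathfrak H'$, and then $r\ge r(z)$ on every set $\Gamma\alpha^{2n}\Gamma z$. These sets become equidistributed in $\Gamma\backslash\mathfrak H$ [COU01]. Thus $r(z)=1$, and by continuity $r=1$ everywhere.

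Every symmetry is therefore a local isometry, and so an element of $\mathrm{PSL}_2(\mathbb R)$ fixing $\pi$. These elements form a group containing $\Gamma$ with finite index, so they lie in its commensurator $G$. Hence $\Gamma_\pi$ is transitive on the general fibre of $\pi$. □

Taking $\ell=2$, we see that the parametrization of a new curve of genus $\ge61$ is standard.

## 4. Normalizing

Let $R=\begin{pmatrix}\mathbb Z&\mathbb Z\\N\mathbb Z&\mathbb Z\end{pmatrix}$ and $R_p=R\otimes\mathbb Z_p$. The normalizer of this Eichler order in $G$ is $\Gamma_0^*(N)$.

**Proposition 4.1.** *Let $\pi$ be a reduced parametrization over $k$ of level $N$.*

1. *We have $[\Gamma_\pi:\Gamma_\pi\cap\Gamma_0^*(N)]\ll1$.*
2. *If $k=\mathbb Q$, then $\Gamma_\pi$ normalizes $R_p$ for every prime $p\nmid\gcd(N,30)$.*
3. *If $k=\mathbb Q$ and $\Gamma_\pi$ meets $w_Q\Gamma_0(N)$, then $\pi$ is fixed by all diamond operators $\langle s\rangle$ with $s\equiv1\pmod{N/Q}$.*

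*Proof.* Let $\mathcal F$ be the field of modular functions of all levels with Fourier coefficients in $\mathbb Q^{ab}$. By [Shi71, Chapter 6], $\mathrm{GL}_2(\mathbb A_f)$ acts on $\mathcal F$. Here $\mathrm{GL}_2^+(\mathbb Q)$ acts by substitution, and $\operatorname{diag}(1,s)$, for $s\in\widehat{\mathbb Z}^*$, acts on coefficients by $\zeta\mapsto\zeta^s$. The stabilizer of $j$ is $\mathbb Q^*\mathrm{GL}_2(\widehat{\mathbb Z})$.

Choose $m$ divisible by 30 with $k\cap\mathbb Q^{ab}\subset\mathbb Q(\zeta_m)$, taking $m=30$ if $k=\mathbb Q$. The elements that fix $k\cap\mathbb Q^{ab}$ act $k$-linearly on $k\mathcal F$. Let $\mathcal K$ be the group of those that fix $\pi^*k(C)$ pointwise. It contains the lifts of $\Gamma_\pi$, the closure of $\Gamma_1(N)$, and $\operatorname{diag}(1,s)$ for $s\equiv1\pmod m$. If $k=\mathbb Q$, all $s\in\widehat{\mathbb Z}^*$ are allowed.

Let $K_p$ be the image of $\mathcal K$ in $\mathrm{PGL}_2(\mathbb Q_p)$. Since $j$ is algebraic over $\pi^*k(C)$, a subgroup of finite index in $K_p$ lies in $\mathrm{PGL}_2(\mathbb Z_p)$. So $K_p$ is bounded, and $\operatorname{tr}^2/\det$ is integral on it.

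Put $s=1+m$ if $p\mid m$, and $s=-1$ otherwise. Let $t\in\mathcal K$ be $\operatorname{diag}(1,s)$ at $p$ and 1 elsewhere. If $\eta\in K_p$ is upper triangular, the commutator of a lift of $\eta$ with $t$ is $u((1-s^{-1})\eta_{12}/\eta_{22})$ at $p$ and 1 elsewhere. Modulo $u(\widehat{\mathbb Z})$ this is a rational translation. As $\pi$ is reduced,
$$m\,\eta_{12}/\eta_{22}\in\mathbb Z_p.\tag{1}$$
In the same way, Lemma 2.3 gives $m\,\eta_{21}/\eta_{11}\in N\mathbb Z_p$ for lower triangular $\eta\in K_p$.

We now produce triangular elements, in the manner of [Bor76]. Let $\gamma\in K_p$, $e=\operatorname{diag}(1,0)$ and
$$E=\gamma e\gamma^{-1}=\begin{pmatrix}a&b\\c&1-a\end{pmatrix},\qquad bc=a(1-a).$$
If $\lambda\in m\mathbb Z_p$ and $1+\lambda$ is a unit, then $1+\lambda e$ and $1+\lambda E$ belong to $K_p$. Their product has unit determinant and trace $2+2\lambda+\lambda^2a$. Taking $\lambda=s-1$ gives $m^2a\in\mathbb Z_p$.

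If $p\mid m$, put $\lambda=m^3$. Otherwise $p\ge7$, and we can choose a unit $\lambda$ such that $1\pm\lambda$, $1+\lambda a$ and $1-\lambda(1-a)$ are units. In both cases
$$\tau=\frac{1+\lambda a}{1-\lambda(1-a)}$$
is a unit in $1+m\mathbb Z_p$. The element $\eta=(1-\lambda E)\operatorname{diag}(1,\tau)(1+\lambda E)$ of $K_p$ has
$$\eta_{21}=0,\qquad\eta_{22}=1+\lambda,\qquad\eta_{12}=\frac{-2\lambda^2b}{1-\lambda(1-a)}.$$
By (1), $m^8b\in\mathbb Z_p$. Symmetrically $m^8c\in N\mathbb Z_p$, and so $m^8E\in R_p$.

The order $R$ is spanned by $1$, $e$ and the conjugates of $e$ by $u(1)$ and $\bar u(N)$. Thus $m^8\gamma R_p\gamma^{-1}\subset R_p$ for all $\gamma\in K_p$, and
$$m^8R\subset\gamma R\gamma^{-1}\subset m^{-8}R\qquad(\gamma\in\Gamma_\pi).$$
The number of lattices in this range depends only on $m$. This proves assertion 1, and also assertion 2 for $p\ge7$. If $k=\mathbb Q$ and $p\nmid N$, then $K_p$ contains the maximal bounded subgroup $\mathrm{PGL}_2(\mathbb Z_p)$, so it equals it. This completes assertion 2.

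For assertion 3, let $p^n\,\|\,Q$ and $s\in\mathbb Z_p^*$. Conjugation by an element of $w_Q\Gamma_0(N)$ interchanges the diagonal entries of $R_p$ modulo $p^n$. Its commutator with $\operatorname{diag}(1,s)$, placed at $p$, lies in $\mathcal K\cap R_p^*$, has determinant 1, and has diagonal $(s,s^{-1})$ modulo $p^n$. These commutators induce the stated diamond operators. □

## 5. Classifying

We use two known facts. The only $M>1$ with all prime factors $\ge11$ for which $X_0(M)$ has genus 0 is $M=13$. If $M$ is squarefree and $X_0^*(M)$ has genus 0, then $M\le119$, and $M\le71$ when $M$ is prime [GL98].

*Proof of Theorem 2.1.* Let $C$ be new of level $N$, and assume only $g\ge500$. By section 3, $\pi$ is standard, so $V_\pi=S_2(\Gamma_\pi)$. By Lemma 2.4, $\operatorname{gon}(C)\ge50$.

Let $p\mid N$. The forms in $V_\pi$ have trace zero under $X_1(N)\to X_1(N/p)$, a map of degree at most $p^2$. The images in $C$ of its fibres are therefore linearly equivalent, and they are not all equal. Thus $\operatorname{gon}(C)\le p^2$, and $p\ge11$. Proposition 4.1 now gives $\Gamma_\pi\subset\Gamma_0^*(N)$.

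Let $W$ be the image of $\Gamma_\pi$ in the Atkin–Lehner group. Let $H\subset(\mathbb Z/N\mathbb Z)^*$ be the group of diamond operators fixing $\pi$, and $\nu$ its index. Then
$$\frac{\nu\,\mu(\Gamma_0(N))}{|W|}=\mu(\Gamma_\pi)\ge12(g-1)\ge5988.\tag{2}$$

For a proper divisor $M$ of $N$, put $W_M=\{w_Q\in W:Q\mid M\}$. We claim that $X_0(M)/W_M$ has genus 0. Otherwise there is a nonzero $W_M$-invariant $f\in S_2(\Gamma_0(M))$ that is an eigenvector for all Atkin–Lehner involutions of level $M$. Consider the oldforms
$$f\,\Big|\prod_{p^n\|N,\ p^n\nmid M}(1\pm w_{p^n}).$$
Each is $f$ plus a combination of forms $f(dz)$ with $d>1$, so it is nonzero. They realize every character of the Atkin–Lehner group of level $N$ that extends the character of $\{w_Q:Q\mid M\}$ on $f$. The latter is trivial on $W_M$, so one extension is trivial on $W$. This puts a nonzero oldform in $V_\pi$, a contradiction.

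Suppose that $N$ is composite. By the claim, every prime $p\mid N$ is at most 71. If $p\ne13$, the claim also forces $p\,\|\,N$ and $w_p\in W$. A product of two distinct primes $\ge11$ exceeds 119, so it cannot be a proper divisor of $N$. Moreover $13^3\nmid N$, since $X_0(169)$ has positive genus. Three cases remain, and in each we apply Proposition 4.1(3).

(i) *$N=pp'$ with $p,p'\ne13$.* Here $\nu=1$ and $|W|=4$, so $\mu(\Gamma_\pi)\le36^2$. This contradicts (2).

(ii) *$N=13p$ with $p\neq13$.* Here $\nu\le6$ and $|W|\ge2$, so $\mu(\Gamma_\pi)\le6\cdot14\cdot36=3024$. This again contradicts (2).

(iii) *$N=169$.* If $W\ne1$, then $\nu=1$, contrary to (2). So $W=1$, $\nu\mid78$ and $182\nu\ge5988$. The value $\nu=78$ gives $X_1(169)$, which has oldforms of level 13. Hence $\nu=39$. We check in section 8 that this curve is new of genus 516.

So for $g>516$ the level is a prime $p$. If $W=1$, then $C\simeq X_H(p)$. Otherwise $\nu=1$ and $C\simeq X_0^+(p)$. The isomorphism is defined over $\mathbb Q$, because $\pi$ and the quotient map are.

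Finally, the jacobian of $X_H(p)$ is not $\mathbb Q$-simple in this range of genera. If $\nu>1$, then $J_0(p)$ is a nonzero proper factor, and if $\nu=1$, the jacobian of $X_0^+(p)$ is one. □

**Corollary 5.1.** *The number of new modular curves over $\mathbb Q$ of genus between 2 and $x$ is asymptotic to*
$$\Big(24+12\sum_{\nu\ge1}\frac1{\nu\,\varphi(2\nu)}\Big)\frac{x}{\log x}.$$

*Proof.* By [BGGP05], finitely many have genus $\le516$. The curves of Theorem 2.1 are pairwise nonisomorphic, since $J(C)$ determines $V_\pi$, which determines $\pi$ [BGGP05, §§2.2, 3.1].

The genus of $X_0^+(p)$ is asymptotic to $p/24$. For $p\equiv1\pmod{2\nu}$ there is one curve $X_H(p)$ of index $\nu$, and its genus is $\nu(p+O(1))/12$. Apply the prime number theorem in progressions for each $\nu$. The terms with $\nu\le x^{1/3}$ are dominated by the Brun–Titchmarsh bound. The others contribute $O(\sum_{\nu>x^{1/3}}x/\nu^2)=O(x^{2/3})$. □

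## 6. Estimating

Let $\pi$ be any parametrization over $k$, and let $\mathcal O$ be the ring of integers of $k$. Let $\mathcal C/\mathcal O$ be the minimal regular model of $C$, with dualizing sheaf $\omega$. Put $P=\pi(\infty)$ and
$$h=\widehat{\deg}\det H^0(\mathcal C,\omega),\qquad\mathcal L=P^*\omega.$$
In the definition of $h$, each embedding $\sigma:k\to\mathbb C$ carries the metric $\|\alpha\|^2=\frac i2\int_{C_\sigma}\alpha\wedge\bar\alpha$. To metrize $\mathcal L$, uniformize $C_\sigma$ by the disc $|w|<1$ with $0\mapsto P$, and put $\|dw\|=1$.

The curve $X_1(N)$ has a smooth model $X_\mu(N)$ over $\mathbb Z$, classifying embeddings of $\mu_N$, whose completion along $\infty$ is $\operatorname{Spf}\mathbb Z[[q]]$ [DI95, §§9.3, 12.3]. The smooth locus of $\mathcal C$ has the Néron mapping property [LT16, Theorem 1.1], so $\pi$ extends to $X_\mu(N)_{\mathcal O}$. Hence a local equation $t$ of the section $P$ at a prime $\mathfrak p$ pulls back to a series $t(q)\in q\,\mathcal O_{\mathfrak p}[[q]]$.

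The next lemma compares integrality with analytic size, as in the slope method (cf. [BC22]).

**Lemma 6.1.** *We have $\widehat{\deg}\,\mathcal L\le0$. If $\pi$ is reduced and $t'(q)\equiv0\pmod{\mathfrak p}$, where $\mathfrak p\mid p$, then $\widehat{\deg}\,\mathcal L\le-\log p$.*

*Proof.* Let $bq^r$ be the first nonzero term of $t(q)$. For the second assertion, take instead the first nonzero term with $p\nmid r$, which exists because $\pi$ is reduced.

In both cases, replacing $t$ by $c_1t+c_2t^2+\cdots$ with $c_1\neq0$ preserves $r$ and multiplies $b$ by $c_1$. So $dt\mapsto b$ defines a nonzero map $\mathcal L\to\mathcal O$. In the second case its image lies in $\mathfrak p$.

The conjugate $\pi^\sigma$ lifts to a holomorphic self-map $w(q)$ of the unit disc fixing 0. The Taylor coefficients of $w(q)$ have modulus at most 1. Thus $\mathcal L\to\mathcal O$ has norm at most 1 at every $\sigma$, and both inequalities follow. □

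**Proposition 6.2.** *The conductor $\mathcal N$ of $\operatorname{Res}_{k/\mathbb Q}J(C)$ satisfies $\log\mathcal N\ll g\log g$. If $g=2$, then $|\widehat{\deg}\,\mathcal L|$ and the norms of the primes of bad reduction of $C$ are $O(1)$.*

*Proof.* Let $s_\sigma$ be the minimum of 1 and the length of the shortest closed geodesic of $C_\sigma$. The uniformization is injective on hyperbolic discs of radius $s_\sigma/2$. So the mean value inequality gives
$$(1-|w|^2)\,|\alpha/dw|\le3\|\alpha\|/s_\sigma$$
for every regular differential $\alpha$. By Cauchy's estimate, the coefficient of $w^{n-1}dw$ in $\alpha$ has modulus at most $10n\|\alpha\|/s_\sigma$.

Let $n_1-1<\dots<n_g-1\le2g-2$ be the orders of vanishing of the regular differentials at $P$. Filter $H^0(\mathcal C,\omega)$ by this order. Taking leading coefficients embeds the $i$-th graded piece in $\mathcal L^{\otimes n_i}$. Therefore
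$$h\le\Big(\sum_in_i\Big)\widehat{\deg}\,\mathcal L+g\sum_\sigma\log(20g/s_\sigma).\tag{3}$$

We next bound $s_\sigma$ from below. Suppose that $s=s_\sigma<1$. By the collar theorem [Bus92, Chapter 4], the shortest geodesic has a collar whose two halves each have area at most 2. Conformally, the collar is a cylinder of circumference $s$ and height at least 2. Let $\phi$ increase linearly from 0 to 1 along this cylinder, so that $\int|\nabla\phi|^2\le s/2$.

If the geodesic separates, extend $\phi$ by constants. Each side has area at least $2\pi$, so $\int_{C_\sigma}(\phi-c)^2\ge2$ for every $c\in\mathbb R$. Pulling back to $\Gamma_1(N)\backslash\mathfrak H$ multiplies the energy by $\deg\pi$. By the Schwarz–Pick lemma, it multiplies $\int(\phi-c)^2$ by at least $\deg\pi$. Selberg's bound $\lambda_1\ge3/16$ [Sel65] then gives $s\ge3/4$.

If the geodesic does not separate, $d\phi$ represents a nonzero class in $H^1(C_\sigma,\mathbb Z)$. Then $\rho_\sigma^2\le s/2$, where $\rho_\sigma$ is the length of a shortest nonzero period of the principally polarized jacobian.

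The stable Faltings height of $J(C)$ is at most $h/[k:\mathbb Q]$. So the matrix lemma [Aut13] gives $\sum_\sigma\rho_\sigma^{-2}\ll\max(h,0)+g^2$. In all cases
$$s_\sigma^{-1}\ll\max(h,0)+g^2.\tag{4}$$
From (3), (4) and Lemma 6.1 we get $h\le O(g\log g)$.

The arithmetic Noether formula ([Fal84], [MB89], and [Sai88] for general regular models) reads
$$12h=\omega^2+\sum_{\mathfrak p}\delta_{\mathfrak p}\log N\mathfrak p+\sum_\sigma\delta(C_\sigma)-4g[k:\mathbb Q]\log2\pi.$$
We use three facts about its terms.

- Since $C$ has a rational point, $\delta_{\mathfrak p}=f_{\mathfrak p}+m_{\mathfrak p}-1$ [Liu94]. Here $f_{\mathfrak p}$ is the conductor exponent of $J(C)$, and $m_{\mathfrak p}$ is the number of geometric components of the fibre. It vanishes only at primes of good reduction.
- The Arakelov self-intersection $\omega^2$ of a minimal regular model is nonnegative ([Fal84], [Sun96]).
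- Faltings' invariant satisfies $\delta(C_\sigma)>-2g\log(2\pi^4)$ [Wil17].

It follows that $h\ge-O(g)$ and $\sum\delta_{\mathfrak p}\log N\mathfrak p\ll g\log g$. The first assertion now follows from $\mathcal N=|d_k|^{2g}\prod N\mathfrak p^{f_{\mathfrak p}}$ [Mil72]. If $g=2$, the bad primes are bounded and $h=O(1)$, so (3) and (4) bound $\widehat{\deg}\,\mathcal L$ from below. □

## 7. Bounding

For a curve that is not new, the conductor does not determine the level, since $V_\pi$ may involve forms $f(dz)$ with $d$ large. We now control these forms.

Let $\pi$ be reduced of level $N$. We divide the Petersson product by the area, so that it is $G$-invariant and independent of the level. Let $F=(f_1,\dots,f_g)$, where the $f_j(z)dz$ are the pullbacks of an orthonormal basis of $H^0(C_{\mathbb C},\Omega^1)$. The $f_j$ are orthogonal and have equal norms, and
$$\|F\|^2=\frac{g\deg\pi}{\operatorname{area}(\Gamma_1(N)\backslash\mathfrak H)}.\tag{5}$$
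The following inequality is familiar from proofs of the de Franchis theorem (cf. [Kan86]).

**Lemma 7.1.** *If $\gamma\in G\setminus\Gamma_\pi$, then $\operatorname{Re}\langle F|\gamma,F\rangle\le\|F\|^2/g$.*

*Proof.* On a common modular curve, $\pi$ and $\pi\circ\gamma$ are distinct maps. They have the same degree $d$, since $\|F|\gamma\|=\|F\|$. By the Lefschetz formula, their number of coincidences is
$$2d-2gd\operatorname{Re}\langle F|\gamma,F\rangle/\|F\|^2,$$
and this is nonnegative. □

Write $N=p^nM$ with $p\nmid M$ and $n\ge1$. For $1\le r\le n$, let $\Lambda_r$ be averaging over $\Gamma_1(N/p^r)$, and let $\Theta_r$ be averaging over the translations $u(j/p^r)$. Both are orthogonal projections. In each average, at least $p^r$ distinct translates of $\pi$ occur, by Lemma 2.3 and because $\pi$ is reduced. Lemma 7.1 therefore gives
$$\|\Lambda_rF\|^2,\ \|\Theta_rF\|^2\le\kappa_r\|F\|^2,\qquad\kappa_r=\frac1g+\Big(1-\frac1g\Big)p^{-r}.\tag{6}$$

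Let $S^{\le c}\subset S_2(\Gamma_1(N))$ be the span of the forms $f(dz)$, where $f$ is a newform whose level has $p$-adic valuation at most $c$. Put $\beta=\operatorname{diag}(p,1)$.

**Lemma 7.2.**

1. *We have $(1-\Theta_r)S^{\le c}\subset S_2(\Gamma_1(p^{c+r+1}M))$.*
2. *Each $\phi\in S^{\le0}$ is uniquely $\sum_{i=0}^n\phi_i|\beta^i$ with $\phi_i\in S_2(\Gamma_1(M))$. If $n\le6$, then $\|\phi\|^2=(1+O(p^{-1/2}))\sum\|\phi_i\|^2$.*

*Proof.* For a newform $f=\sum a_jq^j$ with Nebentypus $\varepsilon$, put
$$f^\flat=(1-\Theta_1)f=f(z)-a_pf(pz)+p\varepsilon(p)f(p^2z).$$
Then $f=\sum_ja_{p^j}f^\flat(p^jz)$. For $p\nmid d$, it follows that $(1-\Theta_r)f(p^idz)$ is a combination of the forms $f^\flat(p^jdz)$ with $j<r$. This proves the first assertion.

The decomposition in the second is given by newform theory. The cross terms in $\|\phi\|^2$ are computed by the averaged double coset operators of $\beta^i$, $1\le i\le n$. These are normal, and their eigenvalues have modulus
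$$\frac{|a_{p^i}-\varepsilon(p)a_{p^{i-2}}|}{p^i+p^{i-1}}\qquad(a_{p^{-1}}=0).$$
This is $O(p^{-i/2})$, since $|a_p|\le2\sqrt p$. □

**Proposition 7.3.** *If $g\ge3$, then $\log N\ll\log g$.*

*Proof.* If $n\ge7$, put $c=n-7$ and $r=3$. If $n\le6$, put $c=0$ and $r=1$. Let $\Phi$ be the projection of $F$ to $(S^{\le c})^g$. We write $\Phi=\Phi'+\Phi''$, with $\Phi'$ of level $N/p^r$ and $\Theta_r\Phi''=\Phi''$. By Lemma 7.2, we can take $\Phi'=(1-\Theta_3)\Phi$ in the first case and $\Phi'=\Phi_0$ in the second. By (6),
$$\|\Phi\|^2=\langle\Lambda_rF,\Phi'\rangle+\langle\Theta_rF,\Phi''\rangle\le\sqrt{2\kappa_r}\,\|F\|\,\big(\|\Phi'\|^2+\|\Phi''\|^2\big)^{1/2}.$$

In the first case the last factor is $\|\Phi\|$, and $2\kappa_3\le5/6$. In the second it is $(1+O(p^{-1/2}))\|\Phi\|$ for large $p$, and $2\kappa_1\le2/3+O(1/p)$. So, unless $p^n$ is below an absolute constant,
$$\|\Phi\|^2\le\tfrac56\|F\|^2.$$
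The projection of $V_\pi$ to the orthogonal complement of $S^{\le c}$ then has rank at least $g/6$.

Let $A\subset J_1(N)$ be the sum of the isotypic components of the newforms whose level is divisible by $p^{c+1}$. We have shown that $\dim\pi_*(A_k)\ge g/6$. So the image of $A$ in $\operatorname{Res}_{k/\mathbb Q}J(C)$ also has dimension at least $g/6$. This image is isogenous to a product of Shimura's varieties $A_f$, and $A_f$ has conductor $\operatorname{level}(f)^{\dim A_f}$ [Car86]. Hence
$$v_p(\mathcal N)\ge(c+1)g/6\ge ng/42.$$
Multiply by $\log p$, sum over $p$, and apply Proposition 6.2. □

For $g=2$ we have $2\kappa_r>1$, and another argument is needed.

**Proposition 7.4.** *If $g=2$, then $N\ll1$.*

*Proof.* If a newform $f$ occurs in $F$, then $A_f$ is an isogeny factor of $\operatorname{Res}_{k/\mathbb Q}J(C)$. So $V_\pi\subset S^{\le c}$ with $c=v_p(\mathcal N)$, and $\mathcal N\ll1$. We bound first the exponents and then the primes of $N$.

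*The exponents.* We claim that $n\le c+4$. Otherwise put $u=u(1/p)$ and $v=\bar u(N/p^2)$. Both $v$ and $uvu^{-1}$ lie in $\Gamma_1(p^{c+2}M)$, which fixes $F'=(1-\Theta_1)F$. Hence $v$ fixes $F-F|u=F'-F'|u$. The class of $\pi(z)-\pi(uz)$ therefore changes by a constant under $v$. This constant is zero, because $v$ fixes the cusp 0. Thus
$$\pi(vz)+\pi(uz)\sim\pi(z)+\pi(uvz).$$
For general $z$ the two divisors differ, since $u,v\notin\Gamma_\pi$. So both are canonical. If $\iota$ is the hyperelliptic involution, this says that $\pi v=\iota\pi u$ and $\pi uv=\iota\pi$. Then $\pi v^2=\pi$, contradicting Lemma 2.3.

*The primes.* Suppose that $p\mid N$ is large in terms of $k$. Then $c=0$, $n\le4$, and $C$ has good reduction at a prime $\mathfrak p\mid p$. Write $F=\sum_{i=0}^nF_i|\beta^i$. Lemma 7.2 and (6) give
$$\|F_i\|\le2\|F\|,\qquad\|F_n\|\ge\|(1-\Lambda_1)F\|\ge\tfrac12\|F\|.\tag{7}$$
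Moreover $\|F\|\gg1$, by (5) and the inequality $2\deg\pi>\mu(\Gamma_1(N))/120$. From here on we replace $M$ and $N$ by $5M$ and $5N$, so that $X_1(M)$ is a fine moduli curve.

By Lemma 7.1, $\pi$ is invariant under $\Gamma_1(M)\cap\Gamma_0(p^n)$, because $F$ is. The fibre of $X_\mu(N)$ at $p$ is the Igusa covering of the ordinary locus of $X_1(M)_{\mathbb F_p}$, with group the diamond operators $(\mathbb Z/p^n\mathbb Z)^*$. So $\pi$ reduces to a morphism
$$\bar\pi:X_1(M)_{\mathcal O/\mathfrak p}\longrightarrow\mathcal C_{\mathcal O/\mathfrak p}.$$
By Lemma 6.1 and Proposition 6.2, $t'(q)\not\equiv0\pmod{\mathfrak p}$. Hence $\bar\pi$ is nonconstant and separable. If $a$ is the area of $\Gamma_1(M)\backslash\mathfrak H$, the Hurwitz formula gives $\deg\bar\pi\le a/4\pi$.

The maps $\beta^i:X_1(N)\to X_1(M)$ induce a surjection $J_1(N)\to J_1(M)^{n+1}$. By the decomposition of $F$, a multiple of $\pi_*$ factors through it. So there are an integer $s\ge1$ and $k$-homomorphisms $\alpha_i:J_1(M)\to J(C)$ with $s\pi_*=\sum\alpha_i\beta^i_*$. Since $\beta^i$ acts by $q\mapsto q^{p^i}$, reduction gives
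$$s\bar\pi_*=\sum_{i=0}^n\bar\alpha_i\circ\mathrm{Frob}^i.$$

Consider the Rosati norm $|\alpha|^2=\frac12\operatorname{Tr}(\alpha\alpha^\dagger)$ on homomorphisms between these jacobians. It is positive definite and is preserved by reduction. It satisfies
$$|\alpha\circ\mathrm{Frob}|=\sqrt p\,|\alpha|,\qquad|\bar\pi_*|^2=2\deg\bar\pi\le a,\qquad|\alpha_i|^2=s^2a\|F_i\|^2.$$
The triangle inequality and (7) now give
$$1\ge p^{n/2}\|F_n\|-\sum_{i<n}p^{i/2}\|F_i\|\ge p^{n/2}\Big(\frac12-\frac8{\sqrt p}\Big)\|F\|.$$
This bounds $p$. □

*Proof of Theorem 2.2.* By the last two propositions, $\log N\ll\log g$. By Chebotarev's theorem, there is a prime $\ell\nmid N$ that splits completely in $k$ and satisfies $\ell\ll\log N\ll\log g$. For large $g$ we have $2\ell+2<(g-1)/10$. Then $\pi$ is standard, by Lemmas 2.4 and 3.1 and Proposition 3.2.

So exceptional reduced parametrizations have bounded genus, and hence bounded level. By the de Franchis–Severi theorem they are finite in number. This proves (2), and shows that they satisfy (1).

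If $\pi$ is standard, Proposition 4.1(1) and Lemma 2.4 give
$$\mu^*(N)\ll\mu(\Gamma_\pi)<120\operatorname{gon}(C)\le120(g+1).\qquad\square$$

**Remark 7.1.** Theorem 2.2(2) and Proposition 4.1(2) prove the conjecture of [DO25] for all but finitely many $p$. We have not enumerated the exceptional parametrizations, nor the new curves of genus at most 516. The constants in Theorem 2.2 depend on $k$, and we make no claim over $\overline{\mathbb Q}$.

## 8. Two examples

We first complete the proof of Theorem 2.1. Let $H=\{\pm1,\pm70\}$, the subgroup of index 39 in $(\mathbb Z/169\mathbb Z)^*$. The oldforms of level 169 come from the two newforms of level 13. Their characters have order 6 and take the value $-1$ at $70\equiv5\pmod{13}$. So no nonzero oldform is fixed by $H$, and $X_H(169)$ is new.

The curve $X_1(169)$ has $\mu=14196$, no elliptic points and 228 cusps, so its genus is 1070. The involution $\langle70\rangle$ fixes no cusp. Its fixed points are the $2\cdot39$ points above the two elliptic points of order 2 of $X_0(169)$. The Hurwitz formula gives $2138=2(2g-2)+78$, that is, $g=516$.

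Exceptional parametrizations do exist. The curve
$$C_{1916}:\ y^2=x^5+3x^4-7x^3+5x^2-2x+1$$
of [GG03] is new of level $4\cdot479$. By Proposition 4.1, $\Gamma_\pi$ normalizes $R_p$ for all odd $p$. It is bounded at 2, so it stabilizes a vertex or an edge of the tree of $\mathrm{PGL}_2(\mathbb Q_2)$. Thus it is conjugate to a subgroup of $\Gamma_0^*(479)$ or $\Gamma_0^*(958)$, and $\mu(\Gamma_\pi)\ge240$. By Lemma 2.4, $X_{\Gamma_\pi}$ has gonality greater than 2, so it is not isomorphic to $C_{1916}$.
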